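\documentclass[11pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vh}{\mathbf{h}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vk}{\mathbf{k}}
\newcommand{\vj}{\mathbf{j}}
\newcommand{\disc}{\mathrm{disc}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{problem}{Problem}
\newtheorem*{theoremrs}{Theorem RS}
\newtheorem*{theoremfe}{Theorem FE}

\begin{document}
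\title{Effective Roth and Schmidt theorems\\ for almost all algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the constants in the theorems of Roth and Schmidt depend
on the algebraic numbers being approximated. Let $d>r\ge1$ and
$\epsilon>0$. We prove that almost every real algebraic number $\xi$
of degree $d$ satisfies
$|\xi-\alpha|\ge H(\xi)^{-\epsilon}H(\alpha)^{-r-1-\epsilon}$ for
every algebraic $\alpha$ of degree at most $r$. The bound for the
number of exceptional $\xi$ is effective and saves a power of the
height. The main step is an effective Subspace Theorem for almost all
number fields in any regular Galois family: for all linear forms over
such a field, the heights of the exceptional subspaces are bounded by
a polynomial in the heights of the forms and of the parameter. In
particular, Roth's theorem holds with an effective polynomial constant
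throughout 100\% of cubic fields. All results are unconditional.
\end{abstract}

{\footnotesize{{\em Keywords}: Roth theorem, Subspace Theorem,
effectivity, approximation to algebraic numbers, Thue inequalities.

Math Subject Classification 2020: 11J68, 11J87, 11D59}}

\section{Introduction}

We write $\AA_d$ for the set of real algebraic numbers of degree $d$.
The height $H(P)$ of a polynomial is the largest modulus of its
coefficients, and the height of an algebraic number is that of its
minimal polynomial over $\ZZ$. For a single $\xi\in\AA_d$, the order
of approximation by numbers of smaller degree was determined by
Roth~\cite{roth} and Schmidt~\cite{schmidt}.

\begin{theoremrs}
Let $\xi\in\AA_d$, $1\le r<d$ and $\epsilon>0$. There is
$c(\xi,\epsilon)>0$ such that
$|\xi-\alpha|\ge c(\xi,\epsilon)H(\alpha)^{-r-1-\epsilon}$ for all
algebraic $\alpha$ of degree at most $r$.
\end{theoremrs}

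The exponent $r+1$ cannot be lowered for any $\xi$,
see~\cite[Theorem 2.9]{bugeaud_book}. The proofs, however, give no
value for the constant.

\begin{problem}
Bound $c(\xi,\epsilon)$ from below in terms of $H(\xi)$.
\end{problem}

Badziahin~\cite{badziahin} made this precise by introducing the set
$D_{d,r}$ of pairs $(u,v)$ for which
$|\xi-\alpha|\gg H(\xi)^{-u}H(\alpha)^{-v}$ holds on
$\AA_d\times\AA_r$. He showed that points of $D_{3,1}$ with
$2\le v\le3$ satisfy $u\ge10-3v$, and that the abc-conjecture makes
this description essentially complete. Further necessary conditions,
such as $u\ge r$ for $d>r$, are due to Dubickas and Bugeaud,
see~\cite{bugeaud_dist}.

In the other direction, linear forms in logarithms lower the Liouville
exponent $d$ for $r=1$ by a small amount depending on
$\xi$~\cite{feldman}. Much better effective exponents are known for
special numbers that possess an unusually good first
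approximation~\cite{baker,bombieri}. The moving target theorems of
Vojta~\cite{vojta} and Ru and Vojta~\cite{ru_vojta} allow $\xi$ to
vary, but only in a fixed field, and they are ineffective. An effective
abc inequality makes Roth's theorem effective for each $\xi$
\cite[Chapter 12]{bom_gub}, and inequalities of this type recently
announced by OpenAI are applied to cubic and quartic Thue equations
in~\cite{chudnovsky}. We make no use of them. As far as we know, the
abc inequality yields neither a polynomial constant in Roth's theorem
for $d\ge4$ nor an effective Subspace Theorem in three or more
variables.

There are $\asymp X^{d+1}$ numbers in $\AA_d$ of height at most $X$.
We solve the problem for almost all of them, for all degrees.

\begin{theorem}\label{th1}
Let $d>r\ge1$ and $\epsilon>0$. There is $\delta>0$ such that all but
$O(X^{d+1-\delta})$ of the numbers $\xi\in\AA_d$ with $H(\xi)\le X$
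have the following property. For every nonzero $P\in\ZZ[x]$ and every
algebraic $\alpha$, both of degree at most $r$,
$$
|P(\xi)|\ge \frac{1}{H(\xi)^{\epsilon}H(P)^{r+\epsilon}},\qquad
|\xi-\alpha|\ge\frac1{H(\xi)^{\epsilon}H(\alpha)^{r+1+\epsilon}}.
$$
The number $\delta$ and the implied constant are effectively
computable from $d$ and $\epsilon$.
\end{theorem}

Thus every pair $(u,v)$ with $u>0$ and $v>r+1$ becomes admissible once
a set of $\xi$ of density zero is removed. The closest earlier result
that we know is due to Adiceam and Shirandami~\cite{adi_shi}. They
treat effectivity in the theorems of Roth and Schmidt statistically,
with estimates suited to approximants that are small compared with the
algebraic data. In Theorem~\ref{th1} the height of $\alpha$ is
unrestricted. This has the following consequence.

\begin{corollary}\label{cor1}
Let $d\ge2$, $\epsilon>0$ and $0<c<1$. The number of
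$\xi\in\AA_d\cap[0,1]$ with $H(\xi)\le X$ for which
$|\xi-p/q|<cq^{-2-\epsilon}$ has a rational solution is
$O(cX^{d+1}+X^{d+1-\delta})$. Here $\delta>0$ and the implied constant
depend effectively on $d$ and $\epsilon$ alone.
\end{corollary}

So one computable Roth constant serves 99\% of the algebraic numbers
of degree $d$ in the unit interval.

Theorem~\ref{th1} comes from a result about fields. Let
$\vt=(t_1,\ldots,t_N)$. By a \emph{regular family} we mean a
polynomial $\Phi\in\ZZ[\vt,Y]$, monic of degree $g\ge2$ in $Y$ and
irreducible over $\CC$, one of whose roots generates a Galois
extension of $\QQ(\vt)$. Let $\Delta(\vt)$ be its discriminant. For
rational $\vt$ with $\Delta(\vt)\ne0$, let $K_\vt\subset\CC$ be the
splitting field of $\Phi(\vt,Y)$. It is generated by any one root, so
its degree is at most $g$. The splitting field of the general
polynomial of degree $d$ gives such a family, and so does
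$\QQ(\sqrt{t_1},\ldots,\sqrt{t_N})$. For an integer $X\ge2$ put
$$
\Gamma_X:=X^{-1}\ZZ^N\cap[-1,1]^N .
$$
The supremum norm is denoted by $\|\cdot\|$.

\begin{theorem}\label{th2}
Let $\Phi$ be a regular family, $n\ge2$ and $\epsilon>0$. There are
effectively computable $C,\delta>0$ such that all but
$O(X^{N-\delta})$ of the points $\vt\in\Gamma_X$ have the following
property. Let $L_1,\ldots,L_n$ be any linearly independent linear
forms in $n$ variables whose coefficients lie in $K_\vt$ and have
heights at most $H$. Then every nonzero solution $\vx\in\ZZ^n$ of
\begin{equation}\label{subspace}
|L_1(\vx)\cdots L_n(\vx)|\le\|\vx\|^{-\epsilon}
\end{equation}
satisfies $\vh\cdot\vx=0$ for some $\vh\in\ZZ^n$ with
$0<\|\vh\|\le(XH)^C$. The implied constant is effective.
\end{theorem}

The exceptional set of parameters does not depend on the forms. Hence
the following two statements hold for all elements of a field at once.

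\begin{corollary}\label{cor2}
In the same setting there are effective $C,\delta>0$ such that, for
all but $O(X^{N-\delta})$ points $\vt\in\Gamma_X$, any $\QQ$-linearly
independent $\xi_1,\ldots,\xi_n\in K_\vt$ of heights at most $H$
satisfy
$$
|x_1\xi_1+\cdots+x_n\xi_n|\ge(XH)^{-C}\|\vx\|^{-(n-1)-\epsilon}
\qquad(\vx\in\ZZ^n\setminus\{0\}).
$$
\end{corollary}

\begin{corollary}\label{cor3}
For each $\epsilon>0$ there is an effective $C$ such that 100\% of
cubic fields $K$, ordered by $|\disc K|$, have the following property:
$|\xi-p/q|\ge(|\disc K|\,H(\xi))^{-C}q^{-2-\epsilon}$ for all
irrational $\xi\in K$ and all $p/q\in\QQ$.
\end{corollary}

Finally, we obtain an essentially sharp lower bound for binary forms.

\begin{corollary}\label{cor4}
Let $d\ge3$ and $\epsilon>0$. For an effective $\delta>0$, all but
$O(X^{d+1-\delta})$ of the integer binary forms $F$ of degree $d$ and
height at most $X$ satisfy
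$$
|F(p,q)|\ge X^{1-\epsilon}\max\{|p|,|q|\}^{d-2-\epsilon}
\quad\mbox{for all }(p,q)\in\ZZ^2\setminus\{0\}.
$$
\end{corollary}

In particular, almost no form represents a given nonzero integer. For
the history of this last question see Faye~\cite{faye}, who excludes
solutions of size up to $X^d/(\log X)^d$.

The frame of the proof of Theorem~\ref{th2} is that of Roth and
Schmidt, with the Product Theorem of Faltings~\cite{faltings} as the
zero estimate. If one applies this method to approximations taken from
$m$ different fields of degree $g$, the number of conditions on the
auxiliary polynomial is multiplied by $g^m$, and the construction
fails. We take the fields from $m$ neighbouring parameters and let the
coefficients of the polynomial be algebraic functions of the
parameter, chosen to have rational Taylor expansions. This multiplies
the number of unknowns by $g^m$ as well. The conditions are imposed to
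high order in the distance between the parameters, in the spirit of
Runge's method. The outcome is that few parameters in a short
progression can be exceptional.

Section~\ref{sec2} collects the tools, and
Sections~\ref{sec3}--\ref{sec5} prove Theorem~\ref{th2}. A separate
argument in Section~\ref{sec6} reduces the exponent of $H(\xi)$ to
$\epsilon$. It is related to the determinant method of Bombieri and
Pila~\cite{bom_pil}. Theorem~\ref{th1} and the corollaries are deduced
in Section~\ref{sec7}. We use the symbols $\ll$, $\gg$, $\asymp$ in
their usual sense. All implied constants are effective, and we always
assume that $\epsilon\le1$ and that $X$ is a large integer.

\section{Auxiliary results}\label{sec2}

We use the elementary properties of heights of numbers of bounded
degree. A fixed rational expression in such numbers of height at most
$B$, where $B\ge2$, has height $B^{O(1)}$. Its denominator and its
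conjugates are also at most $B^{O(1)}$. Suppose that the coordinates
of $\vf$ lie in a field of degree at most $g$ and have heights
$B^{O(1)}$. If $\vw$ is an integer vector and $\vf\cdot\vw\ne0$, then
taking the norm gives
\begin{equation}\label{liouville}
|\vf\cdot\vw|\ge B^{-O(1)}\|\vw\|^{-g},\qquad
|\vf'\cdot\vw|\ge B^{-O(1)}\ \mbox{ for some conjugate $\vf'$ of $\vf$}.
\end{equation}
Taking traces against a basis turns a linear equation over a number
field $K$, in rational unknowns, into $[K:\QQ]$ equations over $\QQ$.
The fields below have bases of algebraic integers of height
$X^{O(1)}$, so this costs a factor $X^{O(1)}$ in the size of the
coefficients.

\begin{lemma}\label{small}
For each nonzero $G\in\ZZ[\vt]$ there is $c>0$ such that, for
$0<\kappa\le1$, at most $O(X^{N-c\kappa})$ points of
$X^{-1}\ZZ^N\cap[-2,2]^N$ satisfy $|G(\vt)|<X^{-\kappa}$.
\end{lemma}

\begin{proof}
Either the leading coefficient of $G$ in $t_N$ is smaller than
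$X^{-\kappa/2}$ at $\vt$, or $t_N$ lies within
$X^{-\kappa/(2\deg G)}$ of a root of $G(t_1,\ldots,t_{N-1},\cdot)$.
Now use induction on $N$.
\end{proof}

The next lemma is the Cohen--Serre bound for thin sets, with a fixed
denominator.

\begin{lemma}\label{thin}
Let $\mathcal T\subset\QQ^M$ be a thin set. A cube of side
$S\ge(\log 3X)^3$ contains $O_{\mathcal T}(S^{M-1/3})$ integer points
$\mathbf a$ with $\mathbf a/X\in\mathcal T$.
\end{lemma}

\begin{proof}
The set $\mathcal T$ is covered by finitely many pieces with the
following property~\cite[\S13.2]{serre}. For some $c<1$ and for all
primes $p$ in a set of positive density, the $p$-integral points of
the piece occupy at most $cp^M$ classes modulo $p$. Of these primes,
$\gg S^{1/3}$ are at most $\sqrt S$ and do not divide $X$. The large
sieve~\cite[\S12.1]{serre} gives the claim.
\end{proof}

We need the Product Theorem in the following form.

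\begin{theoremfe}
Let $m,n_0,\ldots,n_m\ge1$ and $0<\sigma\le1$. There is an effective
$c$ with the following property. Let $r_0,\ldots,r_m$ be positive
integers with $r_i\ge cr_{i+1}$ for $i<m$. Let $F\ne0$ be an integer
polynomial, homogeneous of degree $r_i$ in a block $\mathbf X_i$ of
$n_i+1$ variables for each $i$. Let
$V\subset\PP^{n_0}\times\cdots\times\PP^{n_m}$ be an irreducible
subvariety. Suppose that every derivative of $F$ whose orders $j_i$ in
the blocks satisfy $\sum j_i/r_i\le\sigma$ vanishes on $V$. Then for
some $i$ there is a nonzero form $G\in\ZZ[\mathbf X_i]$ that vanishes
on $V$ and satisfies
$$
\deg G\le c,\qquad r_i\log H(G)\le c\,(r_0+\cdots+r_m+\log H(F)).
$$
\end{theoremfe}

This follows from Evertse's explicit version~\cite[Corollary to
Theorems 1 and 2]{evertse}. That result places $V$ in a proper product
subvariety whose factors have bounded degree, are defined over a field
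of bounded degree, and obey the above height bound. The Chow form of a
proper factor gives a hypersurface containing that factor, and $G$ is
the norm to $\QQ$ of its equation.

Now fix a regular family $\Phi$. We record a form of Eisenstein's
theorem. The \emph{length} of a polynomial is the sum of the moduli of
its coefficients.

\begin{lemma}\label{eis}
For each multi-index $\beta$ there is $\Theta_\beta\in\ZZ[\vt,Y]$ of
degree $O(|\beta|+1)$ and length $e^{O(|\beta|)}$ such that every
holomorphic root $\theta$ of $\Phi$ satisfies
$\partial^\beta\theta/\beta!=\Theta_\beta(\vt,\theta)\Delta^{-2|\beta|}$
where $\Delta\ne0$.
\end{lemma}

\begin{proof}
Put $\phi=\Phi_Y(\vt,\theta)$ and write
$\theta(\vt+\phi^2\vh)=\theta+\phi y$. After division by $\phi^2$, the
equation for $y$ takes the form $y=E(\vh,y)$. Here $E$ is a polynomial
over $\ZZ[\vt,\theta]$, and each of its monomials involves $\vh$ or is
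divisible by $y^2$. By iteration, the coefficient of $\vh^\beta$ in
$y$ is a polynomial of degree less than $2|\beta|$ in the coefficients
of $E$, with nonnegative integer coefficients. Its length is a Taylor
coefficient of the convergent solution obtained by replacing all
coefficients of $E$ by $1$, so it is $e^{O(|\beta|)}$. Finally,
$\Delta/\phi\in\ZZ[\vt,\theta]$.
\end{proof}

Fix $\vv\in\ZZ^N$ at which the homogeneous part of $\Delta$ of top
degree does not vanish.

\begin{lemma}\label{disjoint}
If $s_1,\ldots,s_m$ are distinct integers, the splitting fields of the
polynomials $\Phi(\vt+zs_i\vv,Y)$ over $\CC(\vt,z)$ have a compositum
of degree $g^m$. The same holds for $\Phi(\vt+u_i\vv,Y)$ over
$\CC(\vt,u_1,\ldots,u_m)$.
\end{lemma}

\begin{proof}
Each of the fields is Galois of degree $g$. By the choice of $\vv$, no
irreducible factor of $\Delta$ is invariant under translation by
$\vv$. It follows that the polynomials $\Delta(\vt+zs_i\vv)$ are
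pairwise coprime, and so are the $\Delta(\vt+u_i\vv)$. The
intersection of one field with the compositum of the others is
therefore unramified along every divisor of affine space. As complex
affine space is simply connected, this intersection is the base field.
\end{proof}

\section{Relation with rational hyperplanes}\label{sec3}

Fix $\Phi$, $n$ and $\epsilon$. Call $\vt\in\Gamma_X$ with
$\Delta(\vt)\ne0$ \emph{exceptional} if the property in
Theorem~\ref{th2} fails for it with a given large $C$. Following
Schmidt, we replace a solution of~\eqref{subspace} by a hyperplane
spanned by small integer vectors.

\begin{lemma}\label{witness}
There are $\eta\in(0,1]$ and $c_0\ge1$, independent of $C$, such that
for large $C$ every exceptional $\vt$ admits the following data:
\begin{itemize}
\item numbers $B\ge X$ and $Q\ge B^C$, and an integer $\ell$ with
$2\le\ell\le2^n$;
\item independent linear forms $M_1,\ldots,M_\ell$ in $\ell$ variables
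and a vector $\vf\in K_\vt^\ell$, all with coefficients in $K_\vt$ of
heights at most $B^{c_0}$;
\item real numbers $\gamma_1,\ldots,\gamma_\ell\in[-c_0,c_0]$ with sum
zero;
\item independent vectors $\vy_1,\ldots,\vy_{\ell-1}\in\ZZ^\ell$ and a
primitive integer vector $\vw$ orthogonal to them.
\end{itemize}
These data satisfy
\begin{equation}\label{wit}
|M_a(\vy_b)|\le Q^{\gamma_a-\eta}\ \mbox{ for all }a,b,\qquad
0<|\vf\cdot\vw|\le Q^{-\eta/2},\qquad \|\vw\|\ge Q^{\eta/(4g)}.
\end{equation}
\end{lemma}

We call $Q$ the \emph{scale} of $\vt$.

\begin{proof}
Take forms $L_j$ and a solution $\vx$ of~\eqref{subspace} that violate
the conclusion of Theorem~\ref{th2}. Put $B=XH$ and $Q=\|\vx\|$. Since
$\vx$ is orthogonal to a nonzero integer vector of norm at most $Q$,
we have $Q>B^C$. Thus any factor $B^{O(1)}$ is an arbitrarily small
power of $Q$.

We may assume that the forms are real, at the cost of a factor
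$B^{O(1)}$ in their heights and in~\eqref{subspace}. Indeed, if
$\Phi(\vt,Y)$ has a non-real root $\vartheta$, replace each $L_j$ by
$L_j+\overline L_j$ or by
$(\vartheta-\overline\vartheta)(L_j-\overline L_j)$. Some choice
preserves independence.

No $L_j(\vx)$ vanishes, since otherwise taking traces would give a
vector $\vh$ of norm $B^{O(1)}$ orthogonal to $\vx$.
By~\eqref{liouville}, $Q^{-g-1}\le|L_j(\vx)|\le Q^2$. Put
$$
\mu^n=\frac{|\det(L_1,\ldots,L_n)|}{|L_1(\vx)\cdots L_n(\vx)|}
\ge Q^{\epsilon/2},\qquad A_j=\mu|L_j(\vx)|.
$$
The box $|L_j|\le A_j$ has volume $2^n$, so its successive minima
satisfy $\lambda_1\cdots\lambda_n\asymp1$. All $A_j$ and $\lambda_j$
lie between $Q^{-O(1)}$ and $Q^{O(1)}$. The point $\vx$ lies in the
box dilated by $1/\mu$, while $\lambda_n\gg1$. Hence there is $k<n$
with
$$
\lambda_{k+1}>1/\mu,\qquad
\lambda_k/\lambda_{k+1}\ll Q^{-\epsilon/(2n^2)}.
$$

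By Evertse's form of Davenport's lemma~\cite[Lemma 7.5.29]{bom_gub},
after renumbering the forms there are $\vu_1,\ldots,\vu_n\in\ZZ^n$
such that
$$
|L_i(\vu_j)|\ll A_i\min\{\lambda_i,\lambda_j\},
$$
and such that $\vu_1,\ldots,\vu_j$ span the same space as the first
$j$ minimal vectors, for every $j$. In particular $\vx$ lies in the
span of $\vu_1,\ldots,\vu_k$.

Put $\ell=\binom nk$ and $I_0=\{k+1,\ldots,n\}$. For subsets $I,J$ of
$\{1,\ldots,n\}$ of size $n-k$, let $M_I=\bigwedge_{i\in I}L_i$ and
$\vy_J=\bigwedge_{j\in J}\vu_j$. Expanding the determinant gives
$|M_I(\vy_J)|\ll\prod_{i\in I}A_i\lambda_i$. If $I=I_0\ne J$, every
term of the expansion gains a factor $\lambda_k/\lambda_{k+1}$. For
the $\ell-1$ vectors $\vy_J$ with $J\ne I_0$ we have thus bounded each
form $M_I$, and the product of the $\ell$ bounds is at most
$Q^{-\epsilon/(3n^2)}$. This gives the first inequality
in~\eqref{wit}, with $\eta=\epsilon/(3n^22^n)$.

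Up to the order and signs of its coordinates, $\vw$ is proportional to
$\vu_1\wedge\cdots\wedge\vu_k$. The relation
$\vu_1\wedge\cdots\wedge\vu_k\wedge\vx=0$ gives a nontrivial equation
for $\vx$ with coefficients at most $\|\vw\|$. Therefore
$\|\vw\|>B^C$.

Let $\vf_1,\ldots,\vf_\ell$ be the basis dual to $M_1,\ldots,M_\ell$.
The determinant of $\vf_a,\vy_1,\ldots,\vy_{\ell-1}$ is a nonzero
integer times $\vf_a\cdot\vw$. Computing it in the coordinates
$M_1,\ldots,M_\ell$ gives
$$
|\vf_a\cdot\vw|\le B^{O(1)}Q^{-\gamma_a-\eta}.
$$
Suppose that $\vf_a\cdot\vw=0$ whenever $\gamma_a\ge0$. This system
has a nonzero integer solution, so it has one, $\vh$, of norm
$B^{O(1)}$. Then
$$
|\vh\cdot\vy_b|=\Big|\sum_{\gamma_a<0}(\vf_a\cdot\vh)M_a(\vy_b)\Big|
\le B^{O(1)}Q^{-\eta}<1
$$
for all $b$. So $\vh$ is a multiple of $\vw$, which contradicts
$\|\vw\|>B^C$. Hence some $\vf=\vf_a$ with $\gamma_a\ge0$ satisfies
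the second inequality in~\eqref{wit}. The third then follows
from~\eqref{liouville}.
\end{proof}

\section{The auxiliary function}\label{sec4}

Put $S=\lfloor X^{1/C}\rfloor$. A \emph{base point} is an element of
$X^{-1}\ZZ^N\cap[-2,2]^N$. We call a base point $\vt_0$
\emph{generic} if $|\Delta(\vt_0)|\ge X^{-1/8}$ and if
$$
\vp:=(\vt_0,1/X)
$$
is not a zero of any nonzero $G\in\ZZ[\vt,z]$ with $\deg G\le\log C$
and $H(G)\le X^{1/\sqrt C}$.

\begin{proposition}\label{key}
There is an integer $m\ge2$ with the following property, for all large
$C$ and all $X$ large in terms of $C$. Let $\vt_0$ be generic, and let
$s_1,\ldots,s_m\in[0,S)$ be distinct integers such that the points
$\vt_i=\vt_0+s_i\vv/X$ are exceptional, with scales $Q_i$. Let $K$ be
the compositum of the fields $K_{\vt_i}$. Then neither of the
following holds:
\begin{itemize}
\item[(a)] $\log Q_{i+1}\ge C\log Q_i$ for $1\le i<m$;
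\item[(b)] $\max\log Q_i<2\min\log Q_i$ and $[K:\QQ]=g^m$.
\end{itemize}
\end{proposition}

The proof occupies this section and most of the next. We attach an
index $i$ to the data of Lemma~\ref{witness} for $\vt_i$. The
constants $c_0,c_1,c_2,\eta$ do not depend on $m$. Implied constants
may depend on $m$, but not on $C$ or $X$. Put
$$
U=\max_i\log Q_i,\quad d_i=\Big\lfloor\frac U{\log Q_i}\Big\rfloor,\quad
T=\Big\lceil\frac{3c_0mU}{\log X}\Big\rceil,\quad
D=\Big\lfloor\frac{\eta T}{32c_0}\Big\rfloor .
$$
We may assume that $\log X\ge C\ge m$. Since $Q_i\ge B_i^C\ge X^C$, we
have
\begin{gather}
U/2\le d_i\log Q_i\le U,\qquad Cd_i\le T\le\frac{4c_0mU}{\log X},\qquad
D\log X\le\frac{\eta mU}8,\label{par1}\\
T\log(2S)+\sum_i d_i\log B_i\ll U/C.\label{par2}
\end{gather}

The discriminant has no zeros in the complex polydisc
$\|\vt-\vt_0\|\le X^{-1/4}$. So the roots $\theta_1,\ldots,\theta_g$
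of $\Phi$ are holomorphic and bounded there. The functions
$$
\theta_{ij}(\vt,z):=\theta_j(\vt+zs_i\vv)
$$
are therefore holomorphic on the polydisc $\mathcal P$ given by
$\|\vt-\vt_0\|\le1/X$, $|z|\le X^{-1/2}$. Let $h$ be the total degree
of $\Phi$ and put $\vartheta_{ij}=X^h\theta_{ij}(\vp)$. For fixed $i$
these constants are the distinct roots of a monic integer polynomial
of height $X^{O(1)}$, and they generate $K_{\vt_i}$. Consider the
functions
\begin{equation}\label{psi}
\sum_{j=1}^g\vartheta_{ij}^{\,b}\,\theta_{ij}(\vt,z)^a,\qquad 0\le a,b<g.
\end{equation}
By Vandermonde's determinant, their $\CC$-span contains
$1,\theta_{i1},\ldots,\theta_{i1}^{g-1}$. Hence we can choose $g$ of
them that form a basis of $\CC(\vt,z,\theta_{i1})$ over $\CC(\vt,z)$.
Multiplying one chosen function for each $i$, we obtain functions
$\Psi_1,\ldots,\Psi_{g^m}$. They have two properties.

\begin{itemize}
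\item[(i)] They are linearly independent over $\CC(\vt,z)$. This is
Lemma~\ref{disjoint}.
\item[(ii)] Their Taylor coefficients at $\vp$ are rational, and those
of order at most $l$ have a common denominator at most
$X^{c_1m(l+1)}$.
\end{itemize}
For (ii), Lemma~\ref{eis} expresses a Taylor coefficient
of~\eqref{psi} as the sum, over all roots of $\Phi(\vt_i,Y)$, of the
values of one rational polynomial. So it is rational. The same lemma
shows that its denominator divides
$(X^{c}\Delta(\vt_i)^2)^{l+g}$ for a suitable integer $c$ depending
only on $\Phi$.

Let $\vx_i$ be a block of $\ell_i$ variables and write
$\vx=(\vx_1,\ldots,\vx_m)$. The auxiliary function has the form
\begin{equation}\label{aux}
P(\vt,z;\vx)=\sum_{|\nu|\le D}\ \sum_{l=1}^{g^m}
(\vt,z)^\nu\,\Psi_l(\vt,z)\,R_{\nu l}(\vx),
\end{equation}
where each $R_{\nu l}$ is an integer polynomial, homogeneous of degree
$d_i$ in $\vx_i$.

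\begin{lemma}\label{construct}
If $m$ is large in terms of $\Phi,n,\epsilon$, then there are such
$R_{\nu l}$, not all zero, with coefficients at most $e^{O(U/C)}$, for
which
$$
|P(\vt,z;\vx)|\le\exp(U-\eta mU/4)
$$
at all complex points with $\|(\vt,z)-\vp\|\le1/X$ and
$|M_{ia}(\vx_i)|\le2^nQ_i^{\gamma_{ia}-\eta}$ for all $i,a$.
\end{lemma}

\begin{proof}
Expand $P=\sum_\vk P_\vk(\vt,z)\prod_{i,a}M_{ia}(\vx_i)^{k_{ia}}$,
where $\sum_ak_{ia}=d_i$. Let $\Lambda$ be the number of indices
$\vk$, and put
$$
Z_\vk=\sum_i\log Q_i\sum_ak_{ia}\gamma_{ia}.
$$
For uniformly random $\vk$ the $m$ summands are independent and at
most $c_0U$ in modulus. Each has mean zero, because
$k_{i1},\ldots,k_{i\ell_i}$ have the same distribution. Call $\vk$
\emph{heavy} if $Z_\vk>\eta mU/4$. By Chebyshev's inequality there are
at most $16c_0^2\Lambda/(\eta^2m)$ heavy indices.

We require that $P_\vk$ be divisible by $z^T$ for every heavy $\vk$.
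Expand each $\theta_{ij}$ in powers of $z$ by Lemma~\ref{eis}. For
$l<T$, the coefficient of $z^l$ in $\Delta(\vt)^{2T}P_\vk$ becomes a
polynomial in $\vt,\theta_1(\vt),\ldots,\theta_g(\vt)$. Its
coefficients are linear forms over $K$ in the unknown coefficients of
the $R_{\nu l}$. Use $\Phi(\vt,\theta_j)=0$ to make its degree in each
$\theta_j$ less than $g$. Since $D\le T$ and $m\le T$, its degree in
$\vt$ is then at most $T$ times a constant depending only on $\Phi$.
Thus the requirement for one $\vk$ follows from at most $c_2T^{N+1}$
linear equations over $K$. It is essential that $c_2$ does not depend
on $m$. This holds because all the expansions at $z=0$ involve the
same $g$ functions $\theta_j(\vt)$.

As $[K:\QQ]\le g^m$, the numbers of equations over $\QQ$ and of
unknowns are, respectively,
$$
\mbox{at most }\ g^m\Lambda\,\frac{16c_0^2c_2}{\eta^2m}\,T^{N+1}
\qquad\mbox{and at least }\
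\frac{g^m\Lambda}{(N+1)!}\Big(\frac{\eta T}{32c_0}\Big)^{N+1}.
$$
For large $m$ the second number is at least twice the first. After
clearing denominators, the coefficients of the equations are at most
$(2S)^{O(T)}\prod B_i^{O(d_i)}=e^{O(U/C)}$, by Lemma~\ref{eis}
and~\eqref{par2}. The number of unknowns obeys the same bound.
Siegel's lemma gives a nonzero integer solution of size $e^{O(U/C)}$.

Consequently $|P_\vk|\le e^{O(U/C)}$ on $\mathcal P$. For heavy $\vk$
and $|z|\le2/X$, the Schwarz lemma improves this by the factor
$$
(2X^{-1/2})^T\le X^{-T/3}\le e^{-c_0mU}\le e^{-Z_\vk}.
$$
At the points in question, the monomial with index $\vk$ is at most
$\exp(O(U/C)+Z_\vk-\eta mU/2)$, by~\eqref{par1}. So every term, heavy
or not, is at most $\exp(O(U/C)-\eta mU/4)$. Summing over $\vk$ proves
the lemma for large $C$.
\end{proof}

We now fix $m\ge2$ so large that Lemma~\ref{construct} applies and
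\begin{equation}\label{mchoice}
\eta m/8>c_0+4.
\end{equation}
We also put $\omega=1/(8c_0m(c_1m+1))$. By (i), the function $P$ is
not identically zero.

\section{Non-vanishing and the Subspace Theorem}\label{sec5}

Let $W_i\subset\CC^{\ell_i}$ be the hyperplane $\vw_i\cdot\vx_i=0$.

\begin{lemma}\label{nonvan}
Suppose that (a) or (b) holds. Then some derivative
$\partial_{\vt,z}^\beta\partial_\vx^\vj P$ with
\begin{equation}\label{orders}
|\beta|\le\omega T,\qquad \sum_i|\vj_i|/d_i\le1
\end{equation}
does not vanish identically on
$\{\vp\}\times W_1\times\cdots\times W_m$.
\end{lemma}

\begin{proof}
Suppose that all these derivatives vanish there.

We first explain how to pass to integer polynomials. Let $F\ne0$ be a
function given by an integer polynomial in $\vt,z,\vx$, the
$\theta_{ij}$ and the $\vartheta_{ij}$. Assume that this polynomial
has length $e^{O(U/C)}$, degree $O(T)$ in $(\vt,z)$, and degree $O(1)$
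in the $\theta_{ij}$ and $\vartheta_{ij}$. For each $i$, permute
$\theta_{i1},\ldots,\theta_{ig}$ and, independently,
$\vartheta_{i1},\ldots,\vartheta_{ig}$. This gives $(g!)^{2m}$
functions $F^\pi$. Let $F^*$ be the product of those that are not
identically zero. Up to sign, $F^*$ is a coefficient of
$\prod_\pi(Y-F^\pi)$. By the theorem on symmetric polynomials
and~\eqref{par2},
$$
0\ne F^*\in\ZZ[\vt,z,\vx],\qquad \deg_{\vt,z}F^*\ll T,\qquad
\log H(F^*)\ll U/C .
$$
Moreover, $F^*$ is $F$ times a holomorphic function, so it vanishes to
at least the same order as $F$ at every point. We homogenise $F^*$ in
$(\vt,z)$ to a degree $r_0$ with $T\le r_0\ll T$, and regard $\vp$ as
a point of $\PP^{N+1}$.

\smallskip
\emph{Case (a).} The polynomial $P^*$ has degree $r_i=qd_i$ in
$\vx_i$, where $1\le q\le(g!)^{2m}$. By~\eqref{par1} and (a), we have
$r_i/r_{i+1}\gg C$ for $0\le i<m$. Theorem~FE therefore applies to
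$P^*$ and $V=\{\vp\}\times\prod\PP(W_i)$, with a value of $\sigma$
independent of $C$. It gives a form $G$ in one block, with
$\deg G\ll1$ and $r_i\log H(G)\ll U/C$.

If $i=0$, then $G(\vp)=0$ and $\log H(G)\ll(\log X)/C$. For large $C$
this contradicts the genericity of $\vt_0$. If $i\ge1$, then $G$ is
divisible by the primitive form $\vw_i\cdot\vx_i$. Hence
$$
\frac\eta{4g}\log Q_i\le\log\|\vw_i\|\le\log H(G)\ll\frac{\log Q_i}C,
$$
which is also impossible.

\smallskip
\emph{Case (b).} Now all $d_i$ equal $1$. Let $R$ be a nonzero form
among the multilinear forms $R_{\nu l}$. We claim that $R$ does not
vanish on $\prod W_i$.

Let $E_i\subset\CC^{\ell_i}$ be the span of the conjugates of $\vf_i$.
Choose a maximal set $I\subset\{1,\ldots,m\}$ such that $R$ does not
vanish identically on
$\prod_{i\in I}E_i\times\prod_{i\notin I}\CC^{\ell_i}$. Then
$R(\vu_1,\ldots,\vu_m)\ne0$ for some vectors $\vu_i$ that are
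conjugates of $\vf_i$ for $i\in I$ and standard basis vectors for
$i\notin I$. Since $[K:\QQ]=g^m$, the Galois group of $K$ is the
product of the Galois groups of the $K_{\vt_i}$. Applying an
automorphism, we may assume that $\vu_i=\vf_i$ for all $i\in I$. The
value of $R$ is a nonzero algebraic number of bounded degree and
height $e^{O(U/C)}$, so
$$
|R(\vu_1,\ldots,\vu_m)|\ge e^{-O(U/C)}.
$$
By~\eqref{liouville}, choose conjugates $\vf_i'$ with
$|\vf_i'\cdot\vw_i|\ge B_i^{-O(1)}$, and put
$$
\vx_i^*=\vu_i-\frac{\vu_i\cdot\vw_i}{\vf_i'\cdot\vw_i}\,\vf_i'\in W_i .
$$
For $i\in I$ we have $\vx_i^*\in E_i$, and~\eqref{wit} gives
$\|\vx_i^*-\vu_i\|\le e^{O(U/C)-\eta U/4}$. For $i\notin I$ we have
$\vx_i^*-\vu_i\in E_i$. By the maximality of $I$, replacing these
$\vx_i^*$ by $\vu_i$ does not change $R(\vx^*)$. Thus
$$
|R(\vx^*)-R(\vu_1,\ldots,\vu_m)|\le e^{O(U/C)-\eta U/4},
$$
and $R(\vx^*)\ne0$ for large $C$. This proves the claim.

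By (i), the function $\phi=P(\cdot\,;\vx^*)$ is nonzero. By assumption
it vanishes at $\vp$ to order greater than $\omega T$. View $P$ as a
polynomial in $\vx$, and let $\phi_1,\ldots,\phi_k$ be a maximal
$\CC$-linearly independent family among its coefficients. Then
$k\le2^{nm}$, and some generalised Wronskian
$\mathcal W=\det(\partial^{\beta_a}\phi_b)$ with all $|\beta_a|<k$ is
nonzero~\cite{bos_dum}. Since $\phi$ is a nontrivial linear
combination of the $\phi_b$, the order of $\mathcal W$ at $\vp$ is at
least $\omega T-k\ge\omega T/2$. By Lemma~\ref{eis}, the function
$$
F=\mathcal W\prod_i\Delta(\vt+zs_i\vv)^{2k^2}
$$
is of the kind considered at the start of the proof. Multiply $F^*$ by
a coordinate on a new factor $\PP^1$, and apply Theorem~FE with
degrees $(r_0,1)$ and $V=\{\vp\}\times\PP^1$. The resulting form $G$
must belong to the block of $\vp$. As in case (a), this contradicts
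the genericity of $\vt_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Suppose that (a) or (b) holds, and take $\beta,\vj$ from
Lemma~\ref{nonvan}. Put
$$
G(\vx)=\frac1{\beta!\,\vj!}\,
\partial^\beta_{\vt,z}\partial_\vx^\vj P(\vp;\vx).
$$
By (ii), $G$ has rational coefficients with a common denominator at
most $X^{D+c_1m(\omega T+1)}$. Substituting
$\vx_i=\sum_b\zeta_{ib}\vy_{ib}$ gives a nonzero polynomial in the
$\zeta_{ib}$ with the same denominator. The maximum of a polynomial on
the unit polydisc is at least the modulus of each coefficient. So
there is a complex point $\vx$ with
$$
|G(\vx)|\ge X^{-D-c_1m(\omega T+1)},\qquad
|M_{ia}(\vx_i)|\le(\ell_i-1)Q_i^{\gamma_{ia}-\eta}.
$$
The bound of Lemma~\ref{construct} holds on the polydisc about
$(\vp;\vx)$ of radius $1/X$ in $(\vt,z)$ and of radius $Q_i^{-c_0-2}$
in $\vx_i$. Cauchy's inequality and~\eqref{orders} give
$$
|G(\vx)|\le X^{\omega T}e^{(c_0+2)U}e^{U-\eta mU/4}.
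$$
By the choice of $\omega$, we have
$(c_1m+1)(\omega T+1)\log X\le U$ for large $C$. Comparing the two
bounds and using~\eqref{par1}, we obtain
$\eta m/4\le\eta m/8+c_0+4$. This contradicts~\eqref{mchoice}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Fix a large $C$. From now on implied constants may depend on it.

There are at most $X^{1/2}$ polynomials $G$ in the definition of a
generic point. None is divisible by $Xz-1$, since their heights are
less than $X$. So each vanishes at $(\vt_0,1/X)$ for only
$O(X^{N-1})$ base points. Together with Lemma~\ref{small}, this shows
that $O(X^NS^{-1/6})$ base points are not generic, provided that $C$
is large.

For a base point $\vt_0$, call
$(s_1,\ldots,s_m)\in(\ZZ\cap[0,S))^m$ \emph{deficient} unless the
fields $K_{\vt_0+s_i\vv/X}$ are all defined and have a compositum of
degree $g^m$. Tuples with a repeated entry are deficient. By
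Lemma~\ref{disjoint} and Hilbert's irreducibility
theorem~\cite[\S9.2]{serre}, the points $(\vt_0,s_1/X,\ldots,s_m/X)$
given by deficient tuples lie in a fixed thin subset of $\QQ^{N+m}$.
Cover the range by $O((X/S)^N)$ cubes of side $S$ and apply
Lemma~\ref{thin}. There are $O(X^NS^{m-1/3})$ such points in total.
Hence all but $O(X^NS^{-1/6})$ base points are generic and have at
most $S^{m-1/6}$ deficient tuples.

Take such a base point, and consider the integers $s\in[0,S)$ for
which $\vt_0+s\vv/X$ is exceptional. Choose a scale $Q_s$ for each.
Since (a) is impossible, a greedy choice covers the numbers $\log Q_s$
by fewer than $m$ intervals $[A,CA)$, and so by $O(1)$ intervals
$[A,2A)$. Since (b) is impossible, every $m$-tuple of values of $s$
belonging to one of the latter intervals is deficient. Each interval
therefore accounts for at most $S^{1-1/(6m)}$ values of $s$.

Every point of $\Gamma_X$ equals $\vt_0+s\vv/X$ for exactly $S$ pairs
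$(\vt_0,s)$. Summing over the base points, we find
$O(X^NS^{-1/(6m)})$ exceptional points. The $O(X^{N-1})$ zeros of
$\Delta$ are negligible. The theorem follows with $\delta=1/(6mC)$.
\end{proof}

\section{Approximations of moderate height}\label{sec6}

Theorem~\ref{th2} says nothing about approximants whose height is less
than a fixed power of $X$. We treat them here.

\begin{proposition}\label{moderate}
Let $d>r\ge1$, $\epsilon>0$ and $A\ge1$. There is $\delta>0$ such that
the following holds for all but $O(X^{d+1-\delta})$ polynomials
$F\in\ZZ[x]$ of degree $d$ with $H(F)\le X$. Every real root $\xi$ of
$F$ satisfies $|P(\xi)|\ge X^{-\epsilon}H(P)^{-r}$ for all nonzero
$P\in\ZZ[x]$ with $\deg P\le r$ and $H(P)\le X^A$.
\end{proposition}

We vary the constant coefficient of $F$. Along short progressions, the
best approximations turn out to be values of polynomials. Comparing
overlapping progressions extends one such polynomial over a long
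interval, and this leads to a contradiction.

Put $n=r+1$ and $\tau=\epsilon/(4n^2)$. We shall choose, in this
order, an integer $D_0$, a small $\gamma>0$, an integer $D_1\ge D_0$,
and finally very small $\kappa,\zeta>0$. Put
$b=\lfloor X^\zeta\rfloor$. The constants in exponents $O(\kappa)$
depend only on $d$ and $D_0$.

Write $f=F/X=t_dx^d+\cdots+t_0$. By Lemma~\ref{small} we may retain
only those $F$ for which
\begin{equation}\label{nondeg}
|t_d\,\disc f|\ge X^{-\kappa}.
\end{equation}
For complex $|u|\le2X^{-2\kappa}$, the roots of $f+u$ are then simple,
holomorphic in $u$, and at most $X^{2\kappa}$ in modulus. For real $u$
the number and the order of the real roots do not change.

A \emph{cell of level $j$} is a set $\{F_0+sb^j:0\le s<b^2\}$ of
integer polynomials obtained by varying the digits in positions $j$
and $j+1$ of the constant coefficient in base $b$. Formally,
$F_0(0)\bmod b^{j+2}$ lies in $[0,b^j)$. The cells of a given level
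partition $\ZZ[x]$. The cells of levels $j$ and $j+1$ through one
polynomial share $b$ elements. We use the levels $0\le j\le J$, where
$J$ is maximal with $b^{J+2}\le X^{1-\gamma}$, and only the cells that
contain a retained polynomial. In the variable $u$, every cell has
diameter at most $X^{-\gamma}$, and a cell of level $0$ has diameter
at most $X^{-1/2}$. The points of a cell of level $J$ are at least
$X^{-2\gamma}$ apart.

Fix an index $i\le d$ and a power of two $Q$ with $1\le Q\le X^{A+2}$.
To a polynomial whose $i$th real root is $\xi$, attach the norm
$$
\max\{Q^r|x_0+x_1\xi+\cdots+x_r\xi^r|,\ |x_1|/Q,\ \ldots,\ |x_r|/Q\}
$$
on $\RR^n$. The successive minima of $\ZZ^n$ for this norm satisfy
$1/n!\le\lambda_1\cdots\lambda_n\le1$. We write $\|\cdot\|_s$ for the
norm attached to the $s$th element of a cell.

\begin{lemma}\label{polybasis}
There are $D_0=D_0(d,\epsilon,A)$ and $D_1=D_1(d,\epsilon,A,\gamma)$
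with the following property, when $\kappa$ and $\zeta$ are small. Put
$D=D_0$ for level $0$ and $D=D_1$ for the other levels. For each cell
there are $\vx_1(s),\ldots,\vx_n(s)\in\ZZ[s]^n$ of degree less than
$D$, independent over $\QQ(s)$, and numbers $\nu_1\le\cdots\le\nu_n$,
such that
$$
\nu_1\cdots\nu_n\le X^\tau,\qquad
\|\vx_l(s)\|_s\le\nu_l\quad(0\le s<b^2).
$$
\end{lemma}

\begin{proof}
Let $\xi_s$ be the root attached to the $s$th element. The ratio of
the diameter of the cell to the radius $X^{-2\kappa}$ is at most
$X^{-\gamma/2}$, and it is at most $X^{-1/3}$ at level $0$. By
Taylor's formula there are real polynomials $A_1,\ldots,A_r$ of degree
less than $E$ with
$$
|\xi_s^l-A_l(s)|\le Q^{-n}\qquad(0\le s<b^2).
$$
Here $E$ depends only on $d,A,\gamma$, and at level $0$ it does not
depend on $\gamma$.

Take $D>E$. On the $nD$-dimensional space of real polynomial vectors
of degree less than $D$, consider the norm $\max_s\|\vx(s)\|_s$. Put
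$\rho=1/(3nDb^{2D})$. The unit ball contains all vectors of the form
$$
x_l=x_l'+x_l''\quad(1\le l\le r),\qquad x_0=y-\sum_{l=1}^rA_lx_l',
$$
where
\begin{itemize}
\item $x_l'$ has degree less than $D-E$ and coefficients at most
$\rho Q$;
\item $x_l''$ involves only $s^{D-E},\ldots,s^{D-1}$ and has
coefficients at most $\rho Q^{-r}/X$;
\item $y$ has degree less than $D$ and coefficients at most
$\rho Q^{-r}$.
\end{itemize}
These vectors fill a set of volume $(2\rho)^{nD}(Q^nX)^{-rE}$. By
Minkowski's second theorem, the minima of the integer lattice satisfy
$\mu_1\cdots\mu_{nD}\le\rho^{-nD}(Q^nX)^{rE}$. Put
$\nu_l=\mu_{(l-1)D+1}$. Then
$$
\nu_1\cdots\nu_n\le\rho^{-n}(Q^nX)^{rE/D}\le X^\tau,
$$
if we choose first $D$ large and then $\zeta$ small.

A subspace of $\QQ(s)^n$ of dimension $l-1$ projects injectively to
some $l-1$ coordinates. It therefore contains at most $(l-1)D$
polynomial vectors of degree less than $D$ that are independent over
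$\QQ$. So we can choose $\vx_l$ among the first $(l-1)D+1$ minimal
vectors, outside the $\QQ(s)$-span of $\vx_1,\ldots,\vx_{l-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{moderate}]
Fix a choice in Lemma~\ref{polybasis} for each cell, $i$ and $Q$. Call
an element of the cell \emph{regular} if
$\det(\vx_1(s),\ldots,\vx_n(s))\ne0$ there. Fewer than $nD_1$ elements
of a cell are irregular. At a regular element we have
$\lambda_l\le\nu_l$ for all $l$, and comparing the products gives
\begin{equation}\label{compare}
\lambda_l\le\nu_l\le n!\,X^\tau\lambda_l .
\end{equation}
There are $O(\log X)$ choices of the level, $i$ and $Q$. Hence all but
$O(X^{d+1}b^{-2}\log X)$ retained polynomials are regular for all
these choices. We show that such a polynomial $F$ has the required
property.

Suppose that $P$ violates it at the $i$th real root of $F$. Choose $Q$
with $X^{\epsilon/n}H(P)\le Q<2X^{\epsilon/n}H(P)$. The coefficient
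vector of $P$ shows that
$\lambda_1(F)\le2^rX^{-\epsilon/n}=2^rX^{-4n\tau}$. Since
$\lambda_n(F)\gg1$, there is $k<n$ with
$\lambda_{k+1}(F)\gg X^{4\tau}\lambda_k(F)$. The sequence
$\log(\lambda_1\cdots\lambda_l)$ is convex and is at most $0$ at
$l=n$, so we also have
$\lambda_1(F)\cdots\lambda_k(F)\ll X^{-4\tau}$. For every cell through
$F$, inequality~\eqref{compare} and the bound on
$\nu_1\cdots\nu_n$ now give
\begin{equation}\label{gap}
\nu_k\ll X^{-3\tau}\nu_{k+1},\qquad \nu_1\cdots\nu_k\ll X^{-3\tau}.
\end{equation}
By~\eqref{compare} again, $\nu_k<\lambda_{k+1}$ at every regular
element of the cell. At such an element,
$\vx_1(s),\ldots,\vx_k(s)$ span the same space as the first $k$
minimal vectors. This space does not depend on the cell.

Write the elements of the cells through $F$ as $F+Xu$. For level $j$,
let $\vw_j(u)$ be $\vx_1\wedge\cdots\wedge\vx_k$, expressed as a
nonzero polynomial in $u$. The vectors $\vw_j(u)$ and $\vw_{j+1}(u)$
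are proportional at the common regular elements of the two cells, and
there are at least $b-2nD_1$ of these. Their $2\times2$ minors have
degree less than $2nD_1$, so they vanish identically. It follows that
$\vw_J$ and $\vw_0$ are proportional over $\QQ(u)$. Let $\vw$ be the
constant multiple of $\vw_0$ whose largest coefficient has modulus
$1$. Its degree is less than $nD_0$.

Let $\xi(u)$ be the $i$th real root of $f+u$. Let $\iota_u$ denote
contraction with the linear form $x_0+x_1\xi(u)+\cdots+x_r\xi(u)^r$.
On the cell of level $J$ this form is at most $\nu_lQ^{-r}$ at
$\vx_l$, and $\|\vx_l\|\ll\nu_lQX^{O(\kappa)}$. By~\eqref{gap},
$$
\|\iota_u\vw_J(u)\|\ll\nu_1\cdots\nu_k\,Q^{k-1-r}X^{O(\kappa)}
\ll X^{-2\tau}.
$$
At a regular element, $\vw_J(u)$ is a nonzero integer vector, and
$\vw(u)$ is a multiple of it of bounded norm. Hence
$\|\iota_u\vw(u)\|\ll X^{-2\tau}$ there too. The coordinates of
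$\iota_u\vw(u)$ are the sums
$\sum_{l\notin I}\pm w_{I\cup\{l\}}(u)\xi(u)^l$ with $|I|=k-1$. Choose
one that involves the largest coefficient of $\vw$, and write it as
$\sum_{l\le r}p_l(u)\xi(u)^l$. Since $u=-f(\xi(u))$, it equals
$W(\xi(u))$, where
$$
W(x)=\sum_{l=0}^rp_l(-f(x))\,x^l,\qquad \deg W<M:=dnD_0 .
$$

As $r<d$, the polynomials $f^jx^l$ with $l\le r$ have distinct
degrees. Their coefficients are bounded and their leading coefficients
are $t_d^j$. So~\eqref{nondeg} implies $H(W)\gg X^{-O(\kappa)}$. On
the other hand, take $M$ regular elements of the cell of level $J$.
The corresponding points $\xi(u)$ are at most $X^{2\kappa}$ in modulus
and at least $X^{-2\gamma-O(\kappa)}$ apart. Lagrange interpolation
gives
$$
H(W)\ll X^{-2\tau+2M\gamma+O(\kappa)}.
$$
The number $M$ does not depend on $\gamma$, so we may take
$\gamma=\tau/(2M)$. For small $\kappa$ the two bounds for $H(W)$ are
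incompatible.
\end{proof}

\section{Applications to algebraic numbers and Thue inequalities}
\label{sec7}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Remove the exceptional sets of Theorem~\ref{th2} in dimensions
$2,\ldots,n$, and use induction on $n$. The case $n=1$ is trivial. Put
$L=\sum\xi_jx_j$. We may assume that
$|L(\vx)|\le\|\vx\|^{-(n-1)-\epsilon}$. Theorem~\ref{th2}, applied to
$L,x_2,\ldots,x_n$, gives $\vh\cdot\vx=0$ with
$0<\|\vh\|\le(XH)^C$. If, say, $h_n\ne0$, then
$L(\vx)=\sum_{j<n}(\xi_j-\xi_nh_j/h_n)x_j$. The new coefficients are
independent over $\QQ$ and have heights $(XH)^{O(1)}$, so the
induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
The polynomial $t_dx^d+\cdots+t_0$ has Galois group $S_d$ over both
$\QQ(\vt)$ and $\CC(\vt)$. Let $\Phi$ be the minimal polynomial of a
generator of its splitting field that is integral over $\ZZ[\vt]$.
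This is a regular family with $N=d+1$. For an integer polynomial $F$
of degree $d$ and height at most $X$, let $\vt\in\Gamma_X$ be the
coefficient vector of $F/X$. If $\Delta(\vt)\ne0$, then $K_\vt$
contains the roots of $F$. The reducible $F$ correspond to a thin set,
and we discard them by Lemma~\ref{thin}.

Apply Corollary~\ref{cor2} to $1,\xi,\ldots,\xi^r$, with $\epsilon/2$
in place of $\epsilon$. For a suitable $A$ it gives
$|P(\xi)|\ge H(P)^{-r-\epsilon}$ whenever $H(P)>X^A$.
Proposition~\ref{moderate} covers the other $P$. Thus, for all but
$O(X^{d+1-\delta})$ polynomials $F$, every real root satisfies
\begin{equation}\label{final}
|P(\xi)|\ge X^{-\epsilon}H(P)^{-r-\epsilon}\qquad
(0\ne P\in\ZZ[x],\ \deg P\le r).
\end{equation}

Use this with $\epsilon/4$ in place of $\epsilon$. Discard also the
$\xi$ with $H(\xi)<X^{1/2}$ or $|\xi|>X^{\epsilon/(8d)}$. In the
second case the leading coefficient is $O(X^{1-\epsilon/(8d)})$, so a
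power saving remains. The first inequality of the theorem follows. If
$|\xi-\alpha|\le1$ and $P$ is the minimal polynomial of $\alpha$, then
$|P(\xi)|\ll X^{\epsilon/8}H(\alpha)|\xi-\alpha|$. This gives the
second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Theorem~\ref{th1}, with $r=1$ and $\epsilon/5$ in place of $\epsilon$,
excludes all solutions with $q>X^{1/3}$, apart from
$O(X^{d+1-\delta})$ numbers $\xi$. For each $q\le X^{1/3}$ there are
$O(q)$ possible numerators. The minimal polynomial $F$ of $\xi$
satisfies $|F(p/q)|\ll cXq^{-2-\epsilon}$. Once its other coefficients
are fixed, this leaves $O(1+cXq^{-2-\epsilon})$ values for the
constant coefficient. Summing over $p$ and $q$ gives
$O(X^{d+2/3}+cX^{d+1})$ numbers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
There are $\asymp Y$ cubic fields with $|\disc K|\le Y$~\cite{dav_hei}.
Projecting the ring of integers orthogonally to $1$ gives a plane
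lattice of covolume $\asymp|\disc K|^{1/2}$. By a theorem of Terr,
see~\cite{bha_har}, the shapes of these lattices are equidistributed
for a probability measure. Fix a small $\kappa>0$. Then all but $o(Y)$
of the fields have $|\disc K|\ge Y^{1-\kappa}$ and an integral basis
$1,\omega_1,\omega_2$ in which the conjugates of each $\omega_j$
differ by at most $Y^{1/4+\kappa}$.

The index form of this basis is an irreducible integer binary cubic
form, and one of its roots generates $K$. Its value at $(x,y)$ is, up
to sign, the product of the differences of the conjugates of
$x\omega_1+y\omega_2$, divided by $\sqrt{\disc K}$. So its height is
at most $X=\lceil Y^{1/4+4\kappa}\rceil\le|\disc K|$. Apply
Corollary~\ref{cor2} with $n=2$ to the family of the general cubic. At
most $O(X^{4-\delta})$ fields are exceptional, and this is $o(Y)$ for
small $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor4}]
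By symmetry it is enough to treat $|p|\le|q|$. We may assume that
$F(x,1)$ has degree $d$, satisfies~\eqref{nondeg} for a small
$\kappa$, and satisfies~\eqref{final} with $r=1$ and $\epsilon/2$ in
place of $\epsilon$. Its roots $\xi_1,\ldots,\xi_d$ are then at least
$X^{-O(\kappa)}$ apart. In the product
$$
|F(p,q)|=X|t_d|\prod_{j=1}^d|q\xi_j-p|,
$$
all factors but the smallest are at least $X^{-O(\kappa)}|q|$. The
same holds for the smallest if its root is not real, since that root
is separated from its complex conjugate. If its root is real, that
factor is at least $X^{-\epsilon/2}|q|^{-1-\epsilon}$
by~\eqref{final}. Taking $\kappa$ small completes the proof.
\end{proof}

We close with the limits of the method. It counts the exceptional
parameters but does not identify them. It therefore certifies no
individual algebraic number, and it adds no point to the set $D_{d,r}$
itself. For $d\ge3$, Badziahin's examples and those
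in~\cite{bugeaud_dist} show that Theorem~\ref{th1} does have
exceptions. In Theorem~\ref{th2} one expects none, once $C$ is large
enough, and proving this remains open. Our argument also uses the
independence of neighbouring fields in an essential way, in case (b)
of Lemma~\ref{nonvan}. For this reason it does not cover families that
share a fixed subfield larger than $\QQ$, or the $p$-adic Subspace
Theorem.

\end{document}
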